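\documentclass[reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{quotethm}{}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\C{\mathbb C}
\newcommand\E{\mathbb E}
\newcommand\e{\mathrm e}
\newcommand\di{\mathrm d}
\newcommand\Af{\mathfrak A}
\newcommand\Bf{\mathfrak B}
\newcommand\hf{\mathfrak h}
\newcommand\kf{\mathfrak k}
\newcommand\Ac{\mathcal A}
\newcommand\Ec{\mathcal E}
\newcommand\Pc{\mathcal P}
\newcommand\Tc{\mathcal T}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\abs}[1]{\left\lvert #1 \right\rvert}
\newcommand{\norm}[1]{\left\lVert #1 \right\rVert}

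\begin{document}

\title[Many-body delocalization in Landau levels]
{Many-body delocalization in disordered Landau levels and Chern bands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that interacting fermions in a disordered Landau level, or in any band with nonzero Chern number, are not many-body localized. The result holds at infinite temperature, at every filling, for every short range interaction and at every disorder strength. For independent potentials with finite Fisher information, the density operator spreads in time $t$ over a distance at least of order $t^{1/3}$, with constants that do not depend on the interaction. For smooth single site distributions charge is not localized either: every absolute moment of order $p>2$ of the density correlation function is unbounded in time. For a class of potentials with correlations decaying like $|x|^{-2\gamma}$, $0<\gamma<1$, the second moment has upper growth exponent at least $1-\gamma$.
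\end{abstract}

\maketitle

\section{Introduction}

This paper shows that a Landau level cannot be many-body localized. We consider fermions confined to a two-dimensional band with nonzero Hall conductance, with a random potential and an arbitrary short range interaction. In the infinite temperature state, at any filling, we prove that local observables spread at least like a power of time and that charge does not remain localized. No parameter is assumed to be small or large.

Many-body localization is the proposed survival of Anderson localization in interacting systems at positive density \cite{BAA}. A system that is localized at all energies is expected to have a complete family of quasi-local integrals of motion \cite{SPA,HNO}. The dynamical signature is a logarithmic light cone: by time $t$ a local observable has spread over a distance of order $\log t$ at most \cite{HSS,KCA}. The mathematical work has mostly been on the localized side and in one dimension, e.g., \cite{I,DGHP,EK}; see \cite{Hu} for an introduction. Delocalization is much less understood. The avalanche argument \cite{DH}, which predicts that localization is eventually destroyed in two dimensions, assumes that rare regions act as thermal baths.

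Landau levels are a natural test case, because delocalization is known there in the absence of interactions. Bellissard, van Elst and Schulz-Baldes \cite{BES} showed that a localization length diverges between Hall plateaus. Germinet, Klein and Schenker \cite{GKS} proved that each Landau band contains an energy with transport exponent at least $\frac14$; see \cite{GKS2,PRR} for extensions. These energies are believed to be isolated, so it is not clear what they imply for an interacting system at positive density. Nandkishore and Potter \cite{NP} raised this question. Assuming a power law for the one-particle localization length and counting resonances in perturbation theory, they argued that weak interactions destroy localization. Exact diagonalization led Geraedts and Bhatt \cite{GB} to conclude that a single Landau level is not many-body localized at any disorder, and Krishna, Ippoliti and Bhatt \cite{KIB} found the same for topological subbands.

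To our knowledge this prediction has remained unproved. The closest theorems are those of Kapustin and Fidkowski \cite{KF} and of Zhang, Levin and Bachmann \cite{ZLB}, who showed that the ground states of a sum of commuting local, or almost local, projectors have zero Hall conductance. They concern ground states and require uniform locality. They do not allow for the rare resonant regions of a random system, and they give no rate of transport.

We work directly with the dynamics and obtain three results. First, the commutator of two densities at different times spreads at least like $t^{1/3}$ for independent potentials with finite Fisher information, and like $t^{1/4}$ if the single site density only has bounded variation (Theorem~\ref{thmmain}). This excludes a logarithmic light cone. Second, the moments of order $p>2$ of the density correlation function are unbounded (Theorem~\ref{thmcharge}). Third, the slower the charge moves, the faster the commutator must spread (Theorem~\ref{thmtrade}). For potentials with slowly decaying correlations this forces power law transport of charge.

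The idea comes from \cite{GKS}. There the Hall conductance is written as the trace of a commutator. Its change across an interval of localization is a convergent sum of contributions of localized states, each equal to zero, and this is incompatible with its change across a Landau band. An interacting system has no one-particle eigenfunctions and no multiscale analysis, so we proceed as follows.

(1) We express the Hall conductance through a three-point function of the density, in which each triangle is weighted by an area. Formulas of this type are known for projections and for gapped ground states \cite{ASS,BES,Ki,KS}; for a Landau level ours reflects the density algebra of \cite{GMP}. We show that it remains true when the three densities are taken at different times (Lemma~\ref{lemsumrule}). The mechanism is that of \cite[Lemma~3.2]{GKS}, with time in place of energy: switching on finitely many terms of the Hamiltonian changes the kernel by a summable one, and a summable kernel contributes zero.

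(2) The time integral of the three-point function is the derivative of the density correlation function with respect to the potential. If only triangles of size less than $R$ mattered, then a variation of the potential on the scale $R$ would change a correlation function at a rate proportional to $t$.

(3) An independent potential can be shifted by $1/R$ on a square of side $R$ without a noticeable change in its distribution. This observation underlies the bound of Chayes, Chayes, Fisher and Spencer \cite{CCFS} and the argument of Aizenman and Wehr \cite{AW}. It takes over the role of the Wegner estimate. The correlation function in (2) is at most of order $R^2$, so we get $t\le CR^3$.

Three-point functions were used by Prosen \cite{Pr} and Doyon \cite{D} to bound diffusion constants of translation invariant systems from below. In our argument the three-point function is fixed by topology, and the disorder turns it into transport.

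We do not treat finite temperatures, and we do not prove thermalization. We do not expect the exponent $\frac13$ to be optimal. For independent potentials our lower bound on the density correlation function is only logarithmic, although a power law is expected \cite{NP}.

Section~\ref{sectresults} describes the model and states the results. Theorem~\ref{thmmain} is deduced from the more precise Theorem~\ref{thmthree}, and both are proved in Section~\ref{sectdeloc} from four basic properties of the model. These properties are verified in Section~\ref{sectprop}. Section~\ref{sectcharge} contains the proofs of the results on charge.

\begin{notation}
On $\Z^2$ we use the maximum norm $|x|$. We write $\Lambda_r(x)=\{y;\ |y-x|\le r\}$, and $d(y,z,x)$ for the diameter of $\{y,z,x\}$. For operators $\norm{\cdot}_1$ and $\norm{\cdot}_2$ are the trace and Hilbert--Schmidt norms; for functions on $\Z^2$ they are the $\ell^1$ and $\ell^2$ norms. The positive constants $C$ and $c$ may change from line to line.
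\end{notation}

\section{Model and results}\label{sectresults}

Let $\hf=\ell^2(\Z^2;\kf)$, with $\kf$ a separable Hilbert space, and let $\chi_x$ be the projection onto the site $x$. Functions on $\Z^2$ act on $\hf$ by multiplication. A \emph{band} is an orthogonal projection $P$ on $\hf$ such that, for some $m>0$,
\begin{equation}\label{decayP}
\norm{\chi_xP\chi_y}_2\le C\e^{-m|x-y|}\quad\text{for all } x,y\in\Z^2,
\end{equation}
and which commutes with unitaries $U_a$, $a\in\Z^2$, satisfying $U_a\chi_xU_a^*=\chi_{x+a}$. The number of states per site and the Hall conductance (Chern number) of the band are
\begin{equation}\label{sigma}
K=\tr\chi_0P\chi_0,\qquad \sigma=-2\pi i\,\tr\,[P\Theta_1P,P\Theta_2P],
\end{equation}
where $\Theta_j$ is the indicator function of $\{x_j\ge1\}$. The commutator is trace class by \eqref{decayP}; see \cite[Lemma~3.1]{GKS}.

Let $\Af$ be the CAR algebra over $\hf$, and $\Af_X$ the subalgebra generated by the modes in $X\subset\Z^2$. The observables of fermions confined to the band form the algebra $\Bf$ of gauge invariant elements of the CAR algebra over $P\hf$. If $k=PkP$ is trace class, its second quantization $\di\Gamma(k)$ belongs to $\Bf$, and $\norm{\di\Gamma(k)}\le\norm k_1$. The \emph{density} is
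\[
q_x=\di\Gamma(P\chi_xP),\qquad Q(f)=\sum_xf(x)q_x\quad\text{for $f$ real and finitely supported}.
\]

An \emph{interaction} is a family of self-adjoint elements $h_x\in\Bf$, $x\in\Z^2$, such that
\begin{equation}\label{decayh}
\dist\left(h_x,\Af_{\Lambda_r(x)}\right)\le C\e^{-mr}\quad\text{for all } r\ge0,
\end{equation}
and such that the automorphism induced by $U_a$ maps $h_x$ to $h_{x+a}$. It may include a kinetic energy, and its size is arbitrary. Given a disorder strength $\lambda>0$ and a bounded potential $V=\{V_x\}$, we set
\begin{equation}\label{ham}
H_\Lambda=\sum_{x\in\Lambda}H_x,\quad H_x=h_x+\lambda V_xq_x,\qquad
\tau^\Lambda_t(A)=\e^{itH_\Lambda}A\e^{-itH_\Lambda},
\end{equation}
for finite $\Lambda\subset\Z^2$. The dynamics is the norm limit $\tau_t(A)=\lim_{\Lambda\uparrow\Z^2}\tau^\Lambda_t(A)$, which exists for all $A\in\Bf$ (see Section~\ref{sectprop}).

The main example is $\hf=\mathrm L^2(\R^2)$, divided into unit squares, with $P$ the projection onto one Landau level and $U_a$ the magnetic translations. The magnetic field is arbitrary, and $|\sigma|=1$ \cite{ASS,BES}. Let $\psi(r)$ annihilate the vector $P(\cdot,r)$, which has Gaussian decay. For a real even pair potential $u$ with $\int\e^{m|r|}|u(r)|\,\di r<\infty$, such as a screened Coulomb potential,
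\[
h_x=\tfrac12\int_{|r-x|_\infty<\frac12}\int_{\R^2}u(r-r')\,\psi(r)^*\psi(r')^*\psi(r')\psi(r)\,\di r'\,\di r
\]
is an interaction. Then \eqref{ham} is the interacting Landau level with an Anderson-type potential. One may also project onto finitely many Landau levels and include their kinetic energy, or take $\kf=\C^n$ and a band of a Hofstadter or Haldane model.

Let $\rho$ be a compactly supported probability density on $\R$. We consider three kinds of random potentials, and attach to each an exponent $\gamma$.

\begin{itemize}
\item[(V1)] The $V_x$ are independent with density $\rho$, and $\rho$ has bounded variation. We set $\gamma=2$.
\item[(V2)] The $V_x$ are independent with density $\rho$, and $\rho$ is absolutely continuous with finite Fisher information $\int(\rho')^2/\rho$. We set $\gamma=1$.
\item[(V3)] $0<\gamma<1$ and $V_x=\sum_{n\ge0}2^{-\gamma n}\zeta_{n,S_n(x)}$. Here $S_n(x)$ is the square containing $x$ in a partition $\Pc_n$ of $\Z^2$ into squares of side $2^n$. The partition $\Pc_{n+1}$ is chosen uniformly among the four grids whose squares are unions of four squares of $\Pc_n$. Given the partitions, the $\zeta_{n,S}$ are independent with a density $\rho$ as in (V2).
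\end{itemize}
All three are bounded and stationary. The covariance in (V3) is of order $|x|^{-2\gamma}$. We call $\rho$ \emph{smooth} if it is continuous, vanishes outside an open interval, is positive and $C^2$ in that interval, and if $\xi=-\rho'/\rho$ and $\xi'$ have moments of all orders with respect to $\rho$. An example is $\rho(s)=c\exp(-1/(1-s^2))$ on $]-1,1[$.

Fix a filling $0<\nu<1$. The \emph{infinite temperature state} $\la\cdot\ra$ is the gauge invariant quasi-free state in which every mode is occupied with probability $\nu$. We write
\[
\kappa=\nu(1-\nu),\qquad \norm A_\nu=\la A^*A\ra^{1/2}.
\]
Operator spreading is measured by
\begin{equation}\label{moments}
C_t(x)=\E\norm{[\tau_t(q_x),q_0]}_\nu^2,\qquad
M_p(T)=\frac1T\int_0^T\sum_x|x|^p\,C_t(x)\,\di t .
\end{equation}
It matters that the norm is $\norm\cdot_\nu$. A lower bound in operator norm could be obtained from states with a single particle, which do not feel the interaction.

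\begin{theorem}\label{thmmain}
Let $\sigma\neq0$ and assume \textup{(V1)}, \textup{(V2)} or \textup{(V3)}. For each $p>8$ there are $c_p>0$ and $T_0<\infty$, depending only on $p$, $\sigma$, $K$ and the distribution of $V$, such that
\begin{equation}\label{mainbound}
M_p(T)\ge c_p\,\kappa\,(\lambda T)^{\frac{p-8}{2+\gamma}}\qquad\text{whenever }\lambda T\ge T_0,
\end{equation}
for every interaction, every $\lambda>0$ and every filling.
\end{theorem}

\begin{corollary}\label{corlog}
Under the hypotheses of Theorem~\ref{thmmain} there is no logarithmic light cone: no bound $C_t(x)\le C(1+t)^a\e^{-c|x|^b}$ with $a,b>0$ holds for all $t\ge0$ and $x\in\Z^2$.
\end{corollary}

\begin{proof}
Such a bound would give $M_p(T)\le C_p(1+T)^a$ for all $p$.
\end{proof}

The hypothesis $\sigma\ne0$ cannot be dropped. The Anderson model is the case $\kf=\C$, $P=1$, with $h_x$ the hopping terms, and at large disorder $M_p(T)$ is bounded for every $p$ by dynamical localization \cite{A}.

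Theorem~\ref{thmmain} follows from a statement that holds at each time and involves only a response function of the charge. The \emph{density correlation function}
\[
G_t(x)=\la\tau_t(q_x)q_0\ra-\la q_0\ra^2
\]
describes the evolution of a small excess of charge placed at the origin. Its mean response to a change of the potential at $z$, per unit time, is
\begin{equation}\label{Gamma}
\Gamma_t(z,x)=\frac1{\lambda t}\,\E\,\frac{\partial G_t(x)}{\partial V_z}.
\end{equation}

\begin{theorem}\label{thmthree}
Let $\sigma\ne0$ and assume \textup{(V1)}, \textup{(V2)} or \textup{(V3)}. There is $c>0$, depending only on the distribution of $V$, such that
\begin{equation}\label{tail}
\Tc_t(R):=\sum_{z,x:\ d(0,z,x)>R}d(0,z,x)^2\,\abs{\Gamma_t(z,x)}\ \ge\ \frac{\kappa|\sigma|}{18\pi}
\end{equation}
for all $t>0$ and all integers $R\ge1$ with $R^{2+\gamma}\le c|\sigma|\lambda t/K$.
\end{theorem}

We next consider the correlation function itself, through the moments
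\[
D_p(t)=\sum_x|x|^p\,\abs{\E\,G_t(x)} .
\]
For free fermions $G_t\ge0$, and these are the usual moments of the position. With interactions $G_t$ need not be positive, which is why we take absolute values.

\begin{theorem}\label{thmcharge}
Let $\sigma\ne0$ and assume \textup{(V2)} with $\rho$ smooth. For every interaction, every $\lambda>0$, every filling and every $p>2$,
\[
\limsup_{t\to\infty}\frac{D_p(t)}{\log t}>0 .
\]
\end{theorem}

To compare the two kinds of spreading we introduce the exponents
\[
\alpha=\limsup_{t\to\infty}\frac{\log_+D_2(t)}{2\log t},\qquad
\beta=\liminf_{p\to\infty}\,\liminf_{T\to\infty}\frac{\log_+M_p(T)}{p\log T},
\]
where $\log_+=\max\{\log,0\}$. Theorem~\ref{thmmain} gives $\beta\ge\frac1{2+\gamma}$. The Lieb--Robinson bound \eqref{LR} below gives $M_p(T)\le C_p(1+T)^{p+2}$, and hence $\beta\le1$.

\begin{theorem}\label{thmtrade}
Let $\sigma\ne0$ and assume \textup{(V2)} or \textup{(V3)} with $\rho$ smooth. For every interaction, every $\lambda>0$ and every filling,
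\begin{equation}\label{trade}
2\alpha+\gamma\beta\ge1 .
\end{equation}
In particular, in case \textup{(V2)} either $\alpha>0$ or $\beta=1$, and in case \textup{(V3)} we have $2\alpha\ge1-\gamma$.
\end{theorem}

\section{The existence of many-body delocalization}\label{sectdeloc}

This section contains the proofs of Theorems~\ref{thmthree} and~\ref{thmmain}. We first choose test functions. Fix a smooth nondecreasing function $\phi$ on $\R$ with $\phi=0$ on $]-\infty,0]$ and $\phi=1$ on $[1,\infty[$. Fix also a smooth $\eta\colon\R^2\to[0,1]$, equal to $1$ on $[-2,2]^2$ and supported in $]-3,3[^2$. For an integer $R\ge1$ and $x\in\Z^2$ we set
\begin{equation}\label{testf}
\phi_j(x)=\phi(x_j/R),\qquad f_0(x)=\eta(x/R),\qquad f_j=f_0\phi_j\quad(j=1,2).
\end{equation}
Each of $f_0,f_1,f_2$ is supported in $\{|x|<3R\}$, has Lipschitz constant at most $C/R$, and has $\ell^2$ norm at most $6R$. We write $\partial_f=\sum_zf(z)\,\partial/\partial V_z$.

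We use four properties, proved in Section~\ref{sectprop}: TR (trace property), LR (Lieb--Robinson bound), CC (charge conservation) and SP (shifts of the potential).

\begin{quotethm}[\textbf{TR}]
We have $\la AB\ra=\la BA\ra$ for $A,B\in\Bf$. In particular the state is invariant under $\tau_t^\Lambda$ and $\tau_t$. Moreover,
\begin{gather}
\la q_y[q_z,q_x]\ra=\kappa\tr\left(\chi_y[P\chi_zP,P\chi_xP]\chi_y\right),\label{static}\\
\norm{Q(f)-\la Q(f)\ra}_\nu^2\le\kappa K\norm f_2^2 .\label{variance}
\end{gather}
\end{quotethm}

\begin{quotethm}[\textbf{LR}]
There are $C,v,\mu>0$ such that
\begin{equation}\label{LR}
\norm{[\tau^\Lambda_t(q_x),q_y]}+\norm{[\tau^\Lambda_t(H_x),q_y]}\le C\e^{v|t|-\mu|x-y|}
\end{equation}
for all $\Lambda,t,x,y$. The limit $\tau_t$ exists and obeys the same bound. The constants and the convergence are uniform for $V$ in a bounded subset of $\ell^\infty(\Z^2)$, and the convergence is locally uniform in $t$.
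\end{quotethm}

\begin{quotethm}[\textbf{CC}]
If $A\in\Bf$ and $\sum_x\norm{[q_x,A]}<\infty$, then $\sum_x[q_x,A]=0$.
\end{quotethm}

\begin{quotethm}[\textbf{SP}]
Let $f\in\{f_0,f_1,f_2\}$. Let $Y$ be a bounded measurable function of $V$ which is continuously differentiable, with bounded derivatives, in any finitely many of the $V_z$. Then
\begin{equation}\label{SP}
\abs{\E\,\partial_fY}\le CR^\gamma\sup|Y| .
\end{equation}
In cases \textup{(V2)} and \textup{(V3)} we have $\E\,\partial_fY=\E\,Z_fY$, with a random variable $Z_f$ that does not depend on $Y$ and satisfies $(\E|Z_f|^r)^{1/r}\le C_rR^\gamma$ for $r=2$. If $\rho$ is smooth this holds for all $r<\infty$. The constants depend only on $r$ and the distribution of $V$.
\end{quotethm}

For $A,B,B'\in\Bf$ let
\[
\{A,B,B'\}=\la A\,i[B,B']\ra .
\]
By (TR) this bracket is totally antisymmetric. It is therefore bounded by the norm of the commutator of \emph{any} two of its entries, times the norm of the third. The three-point function of the density is
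\[
F_{s,t}(y,z,x)=\{q_y,\tau_s(q_z),\tau_t(q_x)\}.
\]
Applying (LR) to two points that realize the diameter, we obtain
\begin{equation}\label{decayF}
\abs{F_{s,t}(y,z,x)}\le C\e^{v\max\{s,t\}-\mu\,d(y,z,x)}\qquad(s,t\ge0).
\end{equation}
By (CC), $\sum_y[q_y,\tau_t(q_x)]=0$ for all $t$ and $x$. With antisymmetry this shows that $F_{s,t}$ has \emph{vanishing marginals}: its sum over any one of the three variables is zero. These statements also hold with $\tau^\Lambda$ in place of $\tau$, uniformly in $\Lambda$.

We weight triples of sites by
\begin{equation}\label{area}
\Ac(y,z,x)=\det\begin{pmatrix}1&1&1\\ \phi_1(y)&\phi_1(z)&\phi_1(x)\\ \phi_2(y)&\phi_2(z)&\phi_2(x)\end{pmatrix}.
\end{equation}
This is twice the oriented area of a triangle in the unit square, so $|\Ac|\le1$. If $\Ac(y,z,x)\ne0$, then neither $\phi_1$ nor $\phi_2$ is constant on $\{y,z,x\}$. Hence, with $d=d(y,z,x)$,
\begin{equation}\label{support}
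\Ac(y,z,x)\neq0\quad\Longrightarrow\quad y,z,x\in[1-d,R-1+d]^2 .
\end{equation}
In particular $\Ac$ is nonzero on at most $(R+2d)^2$ translates of a given triple.

\begin{lemma}\label{lemsumrule}
For every bounded potential, every $R$ and all $s,t\ge0$,
\begin{equation}\label{sumrule}
\sum_{y,z,x}\Ac(y,z,x)\,F_{s,t}(y,z,x)=-\frac{\kappa\sigma}\pi ,
\end{equation}
and the series converges absolutely.
\end{lemma}

\begin{proof}
Absolute convergence follows from \eqref{decayF} and \eqref{support}. Since these bounds are uniform in $\Lambda$, dominated convergence allows us to replace $\tau$ by $\tau^\Lambda$ with $\Lambda$ finite.

First let $s=t=0$. Fix $y$ and sum over $z$ and $x$. The terms in the expansion of \eqref{area} that do not depend on $z$, or do not depend on $x$, drop out because the marginals vanish. What remains of $\Ac$ is $\phi_1(z)\phi_2(x)-\phi_2(z)\phi_1(x)$, so \eqref{static} gives
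\[
\sum_{z,x}\Ac(y,z,x)F_{0,0}(y,z,x)=2i\kappa\tr\left(\chi_y[P\phi_1P,P\phi_2P]\chi_y\right).
\]
Each $\phi_j$ is a finite convex combination of translates of $\Theta_j$. Any pair of such translates is conjugate to $(\Theta_1,\Theta_2)$ by some $U_a$. Summing over $y$ we therefore get $2i\kappa\tr[P\Theta_1P,P\Theta_2P]=-\kappa\sigma/\pi$.

Now let $s$ and $t$ be arbitrary. We have
\[
(F_{s,t}-F_{s,0})(y,z,x)=\left\{q_y,\tau_s^\Lambda(q_z),\int_0^t\tau^\Lambda_r\left(i[H_\Lambda,q_x]\right)\di r\right\}.
\]
Since $\Lambda$ is finite, \eqref{LR} at time zero shows that this is bounded by $C_{\Lambda,t}\,\e^{-\mu|x|}$. By \eqref{decayF} it is also bounded by $C_{s,t}\,\e^{-\mu d(y,z,x)}$. The geometric mean of the two bounds shows that $F_{s,t}-F_{s,0}$ is summable over all of $(\Z^2)^3$. Its marginals vanish. On the other hand, $\Ac$ is a sum of six bounded functions, each of which is independent of one of the three variables. By Fubini's theorem,
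\[
\sum_{y,z,x}\Ac\,(F_{s,t}-F_{s,0})=0 .
\]
The same argument, with $z$ in the role of $x$, applies to $F_{s,0}-F_{0,0}$.
\end{proof}

\begin{remark}
The Fubini argument does not apply to $F_{s,t}$ itself, which is not summable. This is the reason why \eqref{sumrule} can be nonzero, just as the trace in \eqref{sigma} can be nonzero.
\end{remark}

We now relate $F$ to the potential. For $z\in\Lambda$, Duhamel's formula reads
\[
\frac{\partial}{\partial V_z}\tau^\Lambda_t(A)=\lambda\int_0^ti[\tau^\Lambda_s(q_z),\tau^\Lambda_t(A)]\,\di s .
\]
The right hand side converges as $\Lambda\uparrow\Z^2$, uniformly for bounded $V$. Hence $\la\tau_t(q_x)q_y\ra$ is continuously differentiable in any finitely many of the $V_z$, with bounded derivatives, and
\begin{equation}\label{duhamel}
\frac1{\lambda t}\,\frac{\partial}{\partial V_z}\la\tau_t(q_x)q_y\ra=\overline F_t(y,z,x):=\frac1t\int_0^tF_{s,t}(y,z,x)\,\di s .
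\end{equation}
By stationarity and covariance, $\E\,F_{s,t}$ is translation invariant. Thus
\begin{equation}\label{EF}
\E\,\overline F_t(y,z,x)=\Gamma_t(z-y,x-y).
\end{equation}
For $j=0,1,2$, with indices taken modulo $3$, let
\begin{equation}\label{Y}
Y_{j,t}=\la\tau_t(Q(f_{j+1}))\,Q(f_{j-1})\ra-\la\tau_t(Q(f_{j-1}))\,Q(f_{j+1})\ra .
\end{equation}
Subtracting their means from the $Q$'s does not change $Y_{j,t}$. So \eqref{variance} gives, for all $t$ and $V$,
\begin{equation}\label{Ybound}
\abs{Y_{j,t}}\le72\,\kappa KR^2 .
\end{equation}

\begin{lemma}\label{lemkey}
For all $t>0$, $R\ge1$ and bounded $V$,
\begin{equation}\label{key}
\frac1{\lambda t}\sum_{j=0}^2\partial_{f_j}Y_{j,t}=-\frac{\kappa\sigma}\pi-\Ec_{R,t},
\end{equation}
where the remainder satisfies
\begin{equation}\label{remainder}
\abs{\E\,\Ec_{R,t}}\le9\,\Tc_t(R),\qquad \abs{\Ec_{R,t}}\le CR^5\,\e^{vt-\mu R}.
\end{equation}
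\end{lemma}

\begin{proof}
Multiplying the columns of \eqref{area} by $f_0(y)$, $f_0(z)$ and $f_0(x)$ gives
\begin{align*}
&f_0(y)f_0(z)f_0(x)\,\Ac(y,z,x)\\
&\qquad=\sum_{j=0}^2f_j(z)\left(f_{j+1}(x)f_{j-1}(y)-f_{j-1}(x)f_{j+1}(y)\right).
\end{align*}
By \eqref{duhamel}, the sum of this function against $\overline F_t$ is the left hand side of \eqref{key}. Lemma~\ref{lemsumrule} then yields \eqref{key} with
\[
\Ec_{R,t}=\sum_{y,z,x}\left(1-f_0(y)f_0(z)f_0(x)\right)\Ac(y,z,x)\,\overline F_t(y,z,x).
\]
A triple can contribute only if one of its points has norm larger than $2R$. By \eqref{support} its diameter $d$ is then larger than $R$, and at most $9d^2$ of its translates contribute. The first bound in \eqref{remainder} now follows from \eqref{EF}. The second follows from \eqref{decayF}, since up to translation there are at most $Cd^3$ triples of diameter $d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmthree}]
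Taking expectations in \eqref{key} we get
\begin{equation}\label{keyE}
\frac{\kappa|\sigma|}\pi\le9\,\Tc_t(R)+\frac1{\lambda t}\sum_{j=0}^2\abs{\E\,\partial_{f_j}Y_{j,t}} .
\end{equation}
By \eqref{SP} and \eqref{Ybound} the last term is at most $C\kappa KR^{2+\gamma}/(\lambda t)$, where $C$ depends only on the distribution of $V$. It is at most $\kappa|\sigma|/(2\pi)$ when $R^{2+\gamma}\le|\sigma|\lambda t/(2\pi CK)$.
\end{proof}

The next lemma converts \eqref{tail} into a bound on commutators.

\begin{lemma}\label{lemotoc}
Let $p>8$. If $\Tc_t(R)\ge\kappa|\sigma|/(18\pi)$ for all $t\in[\frac T2,T]$, then
\[
M_p(T)\ge c\,\kappa\,\sigma^2K^{-1}R^{p-8},
\]
where $c>0$ depends only on $p$.
\end{lemma}

\begin{proof}
If $B\in\Bf$ is self-adjoint and $\la B\ra=0$, then \eqref{variance} and duality give
\begin{equation}\label{bessel}
\sum_x\abs{\la B\,\tau_r(q_x)\ra}^2\le\kappa K\norm B_\nu^2\quad\text{for all } r\in\R .
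\end{equation}
Consider the triples $(0,z,x)$ whose diameter is $|z|$. For fixed $z\neq0$ there are at most $9|z|^2$ choices of $x$. Applying \eqref{bessel} with $B=i[q_0,\tau_s(q_z)]$, we find that the sum of $\abs{\E F_{s,t}(0,z,x)}$ over these $x$ is at most $3|z|(\kappa KC_s(z))^{1/2}$. The triples with diameter $|x|$ are treated in the same way, and so are those with diameter $|x-z|$, after translating $z$ to the origin. Therefore
\[
\Tc_t(R)\le3\sqrt{\kappa K}\sum_{|w|>R}|w|^3\,\frac1t\int_0^t\left(C_s(w)^{\frac12}+C_t(w)^{\frac12}+C_{t-s}(w)^{\frac12}\right)\di s .
\]
Since $\sum_{|w|>R}|w|^{6-p}\le C_pR^{8-p}$, the Cauchy--Schwarz inequality gives
\[
\Tc_t(R)^2\le C_p\,\kappa K\,R^{8-p}\Bigl(M_p(t)+\sum_w|w|^pC_t(w)\Bigr).
\]
The average of the last factor over $t\in[\frac T2,T]$ is at most $4M_p(T)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmmain}]
Let $c$ be as in Theorem~\ref{thmthree}, and let $R$ be the largest integer with $R^{2+\gamma}\le c|\sigma|\lambda T/(2K)$. If $\lambda T\ge T_0:=2K/(c|\sigma|)$, then $R\ge1$ and \eqref{tail} holds for all $t\in[\frac T2,T]$. Lemma~\ref{lemotoc} gives \eqref{mainbound}.
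\end{proof}

\section{The validity of the basic properties}\label{sectprop}

\begin{proof}[Proof of \textup{(TR)}]
On the CAR algebra of a finite dimensional subspace of $P\hf$, the state is given by a density matrix that is a function of the particle number. This matrix commutes with all gauge invariant elements, so the state is a trace on them. Such elements are dense in $\Bf$. Invariance follows because $\tau^\Lambda_t$ is an inner automorphism of $\Bf$. For trace class $k$ and $l$ we have the standard identities (see \cite[Section~5.2]{BR})
\[
[\di\Gamma(k),\di\Gamma(l)]=\di\Gamma([k,l]),\qquad
\la\di\Gamma(k)\,\di\Gamma(l)\ra=\nu^2\tr k\,\tr l+\kappa\tr kl ,
\]
and $\la\di\Gamma(k)\ra=\nu\tr k$. They give \eqref{static}. They also show that the left hand side of \eqref{variance} equals $\kappa\norm{PfP}_2^2\le\kappa\norm{Pf}_2^2=\kappa K\norm f_2^2$.
\end{proof}

\begin{proof}[Proof of \textup{(LR)}]
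Let $\Pi$ be the indicator function of $\Lambda_r(x)$. By \eqref{decayP},
\[
\norm{P\chi_xP-\Pi P\chi_xP\Pi}_1\le2\norm{\chi_xP}_2\norm{\chi_xP(1-\Pi)}_2\le C\e^{-mr/2}.
\]
So $q_x$ satisfies \eqref{decayh} with $m/2$ in place of $m$. We average the local approximants over the gauge group and take real parts. It follows that each of $q_x$ and $H_x$ is a sum over $r\ge0$ of even self-adjoint elements of $\Af_{\Lambda_r(x)}$ with norms at most $C\e^{-mr/2}$. Thus $H_\Lambda=\sum_Z\Phi(Z)$ for an even interaction $\Phi$ such that $\sum_{Z\ni y,y'}\norm{\Phi(Z)}$ decays exponentially in $|y-y'|$, uniformly in $\Lambda$.

For such interactions the Lieb--Robinson bound \cite{LR}, in the fermionic version \cite[Theorem~3.1]{NSY}, provides $C,v>0$ and $0<\mu<m/2$ such that
\begin{equation}\label{LRlocal}
\norm{[\tau^\Lambda_t(A),B]}\le C\norm A\norm B\,|X|\,|X'|\,\e^{v|t|-\mu\dist(X,X')}
\end{equation}
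for even $A\in\Af_X$ and $B\in\Af_{X'}$, with $X$ and $X'$ finite. The proof in \cite{NSY} is written for finitely many modes per site. It uses only norm estimates and the fact that even elements with disjoint supports commute, so it holds unchanged for any $\kf$. Summing \eqref{LRlocal} over the local pieces of the two observables gives \eqref{LR}.

For $\Lambda\subset\Lambda'$ and $t\geq0$ we have
\[
\bigl\lVert\tau^{\Lambda'}_{\pm t}(A)-\tau^\Lambda_{\pm t}(A)\bigr\rVert\le\sum_{x\in\Lambda'\setminus\Lambda}\int_0^t\norm{[H_x,\tau^\Lambda_{\pm s}(A)]}\,\di s .
\]
If $A$ is even and local, \eqref{LRlocal} shows that this tends to zero as $\Lambda\uparrow\Z^2$, with the stated uniformity. By density the limit exists for all even $A$. It defines a strongly continuous group of automorphisms, which leaves $\Bf$ invariant because every $\tau_t^\Lambda$ does.
\end{proof}

\begin{proof}[Proof of \textup{(CC)}]
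Let $Q_n=\sum_{|x|\le n}q_x=\di\Gamma(k_n)$. The operators $k_n$ are uniformly bounded and converge strongly to $P$. Conjugation by $\e^{isQ_n}$ maps $a^*(\varphi)$ to $a^*(\e^{isk_n}\varphi)$, so on the CAR algebra over $P\hf$ it converges pointwise to a gauge transformation. In particular it converges to the identity on $\Bf$. Now let $n\to\infty$ in
\[
\e^{iQ_n}A\e^{-iQ_n}-A=i\int_0^1\e^{isQ_n}[Q_n,A]\e^{-isQ_n}\,\di s .
\]
The left hand side tends to $0$. Since $[Q_n,A]$ converges in norm to $\sum_x[q_x,A]\in\Bf$, the right hand side tends to $i\sum_x[q_x,A]$.
\end{proof}

\begin{proof}[Proof of \textup{(SP)}]
In case (V1), integration by parts in $V_z$ bounds $\abs{\E\,\partial Y/\partial V_z}$ by $\sup|Y|$ times the total variation of $\rho$. Since $\norm f_1\le36R^2$, we get \eqref{SP}.

In case (V2), integration by parts gives $\E\,\partial_fY=\E\,Z_fY$ with
\begin{equation}\label{Z}
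Z_f=\sum_zf(z)\,\xi(V_z),\qquad\xi=-\rho'/\rho .
\end{equation}
The $\xi(V_z)$ are independent and centered, with finite variance. For independent, identically distributed, centered variables $\xi_i$ and $r\ge2$, the Marcinkiewicz--Zygmund inequality gives
\begin{equation}\label{MZ}
\Bigl(\E\Bigl|\sum_ic_i\xi_i\Bigr|^r\Bigr)^{\frac1r}\le C_r\left(\E|\xi_1|^r\right)^{\frac1r}\Bigl(\sum_ic_i^2\Bigr)^{\frac12}.
\end{equation}
Since $\norm f_2\le6R$, the claims follow.

In case (V3) we condition on the partitions. Let $E_nf$ be the function obtained by averaging $f$ over the squares of $\Pc_n$, and let $2^N\le R<2^{N+1}$. Then $f=\sum_{n=0}^NW_n$, where $W_n=E_nf-E_{n+1}f$ for $n<N$ and $W_N=E_Nf$. The function $W_n$ is constant on the squares of $\Pc_n$, is bounded by $C2^n/R$, and is nonzero on at most $C(R/2^n)^2$ of these squares. Hence
\[
\partial_f=\sum_{n\le N}\ \sum_{S\in\Pc_n}c_{n,S}\,\frac\partial{\partial\zeta_{n,S}},\qquad c_{n,S}=2^{\gamma n}W_n(S),
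\]
and $\sum c_{n,S}^2\le C\sum_{n\le N}4^{\gamma n}\le CR^{2\gamma}$. We conclude as before, with $Z_f=\sum c_{n,S}\,\xi(\zeta_{n,S})$.
\end{proof}

\section{The transport of charge}\label{sectcharge}

The bound \eqref{Ybound} is far from sharp if charge moves slowly. In this section we improve it and prove Theorems~\ref{thmtrade} and~\ref{thmcharge}. Constants may now depend on the interaction, on $\lambda$ and on $\nu$.

For each $V$, the dynamics extends to a strongly continuous unitary group $\e^{itL}$ on the Hilbert space obtained from $\Bf$ with the inner product $(A,B)=\la A^*B\ra$. Let $\Psi(u)=u^2/(1+u^2)$. For $S>0$ and $T>0$ we define
\begin{gather*}
N_R(S)=\sum_{j=0}^2\E\left(Q(f_j),\Psi(SL)Q(f_j)\right),\qquad
X_{j,T}=\frac1T\int_0^TY_{j,t}\,\di t,\\
\overline D_p(S)=D_p(0)+\int_0^\infty\e^{-s}D_p(sS)\,\di s .
\end{gather*}
The function $N_R$ is nonnegative and nondecreasing.

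\begin{lemma}\label{lemspectral}
\textup{(i)} The functions $D_p$ are locally bounded, and $N_R(S)\le C\,\overline D_2(S)$.

\noindent\textup{(ii)} Let $2<p\le3$ and $\overline D_p(S)<\infty$. Then $N_\infty(S)=\lim_{R\to\infty}N_R(S)$ exists, and
\[
\abs{N_R(S)-N_\infty(S)}\le CR^{2-p}\,\overline D_p(S).
\]

\noindent\textup{(iii)} We have
\begin{align}
\E\abs{Y_{j,t}}&\le C\sum_{k\ge0}2^{-k}N_R(2^kt),\label{EY}\\
\E\abs{X_{j,T}}&\le C\sum_{k\in\Z}2^{-|k|}\left(N_R(2^{k+1}T)-N_R(2^kT)\right).\label{EX}
\end{align}
The constants do not depend on $R$, $S$, $t$ or $T$.
\end{lemma}

\begin{proof}
Let $\Delta_t(x)=\E\left(G_t(x)-G_0(x)\right)$. Differentiating in time at finite $\Lambda$ and passing to the limit, we get
\[
\Delta_t(x)=\sum_{z}\int_0^t\E\,\{q_0,\tau_s(H_z),\tau_s(q_x)\}\,\di s .
\]
By (LR) the bracket is at most $C\e^{vs-\mu d(0,z,x)}$. Since $G_0(x)=\kappa\norm{\chi_xP\chi_0}_2^2$, it follows that $D_p$ is locally bounded. Also, (CC) applied to $H_z$ gives $\sum_x\Delta_t(x)=0$. Therefore
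\begin{align}\notag
\E\norm{\tau_t(Q(f))-Q(f)}_\nu^2&=-2\sum_{x,y}f(x)f(y)\,\Delta_t(x-y)\\
&=\sum_w\Delta_t(w)\sum_y\left(f(y+w)-f(y)\right)^2 .\label{dirichlet}
\end{align}
Since $\Psi(u)=\int_0^\infty\e^{-s}(1-\cos su)\,\di s$, we also have
\begin{equation}\label{laplace}
N_R(S)=\frac12\sum_{j=0}^2\int_0^\infty\e^{-s}\,\E\norm{\tau_{sS}(Q(f_j))-Q(f_j)}_\nu^2\,\di s .
\end{equation}
For $f=f_j$ the sum over $y$ in \eqref{dirichlet} is at most $C|w|^2$, which proves (i).

By \eqref{testf}, $f_j(x)=g_j(x/R)$ for a fixed $g_j\in C_c^\infty(\R^2)$. We claim that
\[
\Bigl|\sum_y\left(f_j(y+w)-f_j(y)\right)^2-\int_{\R^2}(w\cdot\nabla g_j)^2\Bigr|\le C|w|^2\min\Bigl\{1,\frac{|w|}R\Bigr\}.
\]
For $1\le|w|\le R$ this follows from Taylor's formula and a comparison of the Riemann sum with the integral. For $|w|>R$ both terms are at most $C|w|^2$. The right hand side is at most $C|w|^pR^{2-p}$, so \eqref{dirichlet} and \eqref{laplace} give (ii).

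To prove (iii), note that
\[
Y_{j,t}=2i\left(Q(f_{j-1}),\sin(tL)\,Q(f_{j+1})\right).
\]
The same formula holds for $X_{j,T}$ with $\sin(tL)$ replaced by $(1-\cos TL)/(TL)$, a function that we define to be $0$ at $0$. For a bounded Borel function $b$, the spectral theorem gives $2\abs{(A,b(L)B)}\le(A,|b|(L)A)+(B,|b|(L)B)$. It remains to check that
\begin{align*}
|\sin u|&\le\min\{1,|u|\}\le4\sum_{k\ge0}2^{-k}\Psi(2^ku),\\
\abs{\frac{1-\cos u}u}&\le2\min\Bigl\{|u|,\frac1{|u|}\Bigr\}\le C\sum_{k\in\Z}2^{-|k|}\left(\Psi(2^{k+1}u)-\Psi(2^ku)\right).
\end{align*}
All terms in the two series are nonnegative, and a single term suffices in each. We keep the one with $1\le2^k|u|<2$, except that in the first line we keep $k=0$ if $|u|\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmtrade}]
We may assume $\alpha<\frac12$. Let $\alpha<a<\frac12$ and $0<b<(1-2a)/\gamma$. Then $\overline D_2(S)\le C(1+S)^{2a}$. By Lemma~\ref{lemspectral}(i) and \eqref{EY},
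\[
\E\abs{Y_{j,t}}\le Ct^{2a}\qquad\text{for all } t\ge1\text{ and } R\ge1 .
\]
Using (SP), H\"older's inequality and \eqref{Ybound}, we obtain for $r\ge2$ and $t\ge1$
\[
\abs{\E\,\partial_{f_j}Y_{j,t}}\le C_rR^\gamma\left(\sup\abs{Y_{j,t}}\right)^{\frac1r}\left(\E\abs{Y_{j,t}}\right)^{1-\frac1r}\le C_rR^{\gamma+\frac2r}\,t^{2a}.
\]
Choose $r$ so large that $b(\gamma+\frac2r)+2a<1$, and take $R=\lceil T^b\rceil$. The last term in \eqref{keyE} then tends to zero as $T\to\infty$, uniformly for $t\in[\frac T2,T]$. For large $T$, Lemma~\ref{lemotoc} applies and gives $M_p(T)\ge c\,T^{b(p-8)}$ for all $p>8$. Hence $\beta\ge b$. Letting $b\uparrow(1-2a)/\gamma$ and $a\downarrow\alpha$ proves \eqref{trade}. The last two assertions follow from $\beta\le1$.
\end{proof}

For independent potentials, \eqref{trade} allows $\alpha=0$ if $\beta=1$. To treat this borderline case we take $R$ just outside the Lieb--Robinson cone, and use the fact that \eqref{key} holds for each potential and not only on average.

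\begin{lemma}\label{lemborder}
Under the hypotheses of Theorem~\ref{thmcharge}, let $R=\lceil2vT/\mu\rceil$. There is $c>0$ such that $\sum_j\E\abs{X_{j,T}}\ge c$ for all large $T$.
\end{lemma}

\begin{proof}
By the second bound in \eqref{remainder}, $\Ec_{R,t}\to0$ as $T\to\infty$, uniformly in $t\le T$ and in $V$. Multiplying \eqref{key} by $\lambda t$ and averaging over $t$, we get
\begin{equation}\label{div}
\sum_{j=0}^2\partial_{f_j}X_{j,T}=-\frac{\lambda T}2\left(\frac{\kappa\sigma}\pi+o(1)\right)\quad\text{uniformly in } V .
\end{equation}
Let $Z_j=Z_{f_j}$ be as in \eqref{Z}, and set
\[
\vartheta=\theta\Bigl(R^{-2}\sum_jZ_j^2\Bigr).
\]
Here $\theta\in C_c^1(\R)$ satisfies $0\le\theta\le1$ and equals $1$ on an interval $[0,\ell]$. Since $\E Z_j^2\le CR^2$, we can fix $\ell$, independently of $R$, so that $\E\,\vartheta\ge\frac12$. We have
\[
|Z_j\vartheta|\le CR,\qquad|\partial_{f_j}\vartheta|\le\frac CR\,J,\quad\text{where } J=\sum_{|z|<3R}|\xi'(V_z)| .
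\]
The mean and the variance of $J$ are at most $CR^2$. By \eqref{Ybound}, $\E X_{j,T}^2\le CR^2\,\E|X_{j,T}|$. Writing $J=\E J+(J-\E J)$, we conclude that
\[
\E\,J|X_{j,T}|\le CR^2\left(\E|X_{j,T}|+(\E|X_{j,T}|)^{\frac12}\right).
\]
Now multiply \eqref{div} by $\vartheta$, take expectations and integrate by parts. There are no boundary terms, since $\vartheta X_{j,T}$ is bounded and $\rho$ vanishes at the endpoints of its support. For large $T$ we obtain
\[
cT\le\sum_j\abs{\E\left(Z_j\vartheta-\partial_{f_j}\vartheta\right)X_{j,T}}\le CR\sum_j\left(\E|X_{j,T}|+(\E|X_{j,T}|)^{\frac12}\right).
\]
Since $R\le CT$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmcharge}]
Since $D_p$ increases with $p$, we may assume $2<p\le3$. Suppose that $D_p(t)=o(\log t)$. Then $\overline D_p(S)\le C\log(2+S)$ for all $S>0$, and $\overline D_p(S)=o(\log S)$ as $S\to\infty$. By Lemma~\ref{lemspectral}, $N_\infty$ is nonnegative and nondecreasing, and satisfies the same two bounds.

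Take $T=2^n$ and $R$ as in Lemma~\ref{lemborder}. Combining that lemma with \eqref{EX} and Lemma~\ref{lemspectral}(ii), we find $c>0$ and $n_0$ such that
\[
c\le\sum_{k\in\Z}2^{-|k|}\left(N_\infty(2^{n+k+1})-N_\infty(2^{n+k})\right)+Cn\,2^{-(p-2)n}\qquad\text{for } n\ge n_0 .
\]
We sum over $n_0\le n<n_1$. The differences telescope, so
\[
c\,(n_1-n_0)\le\sum_{k\in\Z}2^{-|k|}N_\infty(2^{n_1+k})+C .
\]
For each $k$ the ratio $N_\infty(2^{n_1+k})/n_1$ tends to zero as $n_1\to\infty$, and it is bounded by $C(1+|k|)$. By dominated convergence the right hand side is $o(n_1)$, which is a contradiction.
\end{proof}

\end{document}
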